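# The least favorable prior for a bounded normal mean has (0.4002… + o(1)) m^{4/3} atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** One observes $Y\sim N(\theta,1)$ and estimates $\theta\in[-m,m]$ under squared error. The least favorable prior has been known to be finitely supported since 1964, but the growth of its support has remained open. The best lower bound was $\Omega(m\sqrt{\log m})$. We prove that the number of atoms is asymptotic to $\frac3{4\pi}(\frac{3\pi}2)^{1/3}m^{4/3}$, and we find their spatial distribution. We also find the exact stretched-exponential rate at which the minimax estimator approaches the Bickel–Levit rule away from the endpoints.

## 1. Introduction

The bounded normal mean is the basic constrained minimax problem, and the building block of minimax theory over hyperrectangles [6]. It has a unique least favorable prior $\mu$, which is symmetric and has finitely many atoms $\theta_1<\dots<\theta_K$. The Bayes rule $\delta$ of $\mu$ is minimax. Its risk $R(\theta)$ is at most the minimax risk $r$ on $[-m,m]$, with equality at every atom. For these facts see [11], [5] and [13, Ch. 4].

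**Previous results.** Casella and Strawderman [5] found $\mu$ for small $m$. Bickel [4] and Levit [14] proved that $r=1-\pi^2/m^2+o(m^{-2})$, using a cosine-squared approximation to $\mu$. The problem of bounding $K=K(m)$ is raised in [16]. The best lower bound, due to Barletta and Dytso [3], is $K=\Omega(m\sqrt{\log m})$. We know of no upper bound better than $O(m^2)$, which follows from Jensen's formula as in [7].

**New results.** Put $\kappa_*=3\pi/2$, $\omega=\sqrt{1-r}$ and $d(y)=m-|y|$.

**Theorem 1.** *As $d\to\infty$, uniformly in $m\ge d$, the number of atoms of $\mu$ in $[-m,-m+d]$ is $(1+o(1))\frac3{8\pi}\kappa_*^{1/3}d^{4/3}$. In particular,*
$$K(m)\sim\frac3{4\pi}\Big(\frac{3\pi}2\Big)^{1/3}m^{4/3}.$$

**Theorem 2.** *As $d\to\infty$, uniformly in $m\ge 2d$,*
$$\max_{d(y)\ge d}\Big|\delta(y)-y+\omega\tan\frac{\omega y}2\Big|=\exp\Big(-\big(\tfrac12+o(1)\big)(\kappa_*d)^{2/3}\Big).$$

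**Method and credit.** We start from Gonczarowski's approach to the menu size of auctions [12]. He fixes a dual solution and uses complementary slackness quantitatively: the duality gap is the integral of a nonnegative violation, and a small finite object cannot follow the smooth shape that the dual prescribes.

Here atoms replace menu entries, the minimax estimator is the dual solution, and the smooth shape is the cosine-squared profile. Identity (4) is the gap formula. Localizing the slackness condition with weights, in Section 4 and in Step 3 of Section 5, bounds the slack by the *square* of the local deviation from that profile. We then show that a deviation of size $e^{-\xi^2/2}$ corresponds to $\xi/2\pi$ atoms per unit length.

For a different problem, the capacity of the amplitude-constrained Gaussian channel, a $4/3$ law was derived heuristically in [1]. The lower bound was proved in [9]. The full law, with the same constant as ours, was proved by Li [15] and by Fan, Zou, Gao and Wang [8]. A half-period phase shift under two heat flows also drives [15], and supporting slopes are also used in [8].

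Both of those proofs order the gaps between atoms by total positivity. This works because their optimality condition involves $\log f$, where $f$ is the density of $Y$, and $\log f_1-\log f_2$ has the sign of $f_1-f_2$. Our condition involves $(\sqrt f)''/\sqrt f$, so that comparison is unavailable. We replace it by three ingredients:

- a nonlinear sign-invariant of the heat flow, in the spirit of [10] (Section 3);
- a Carleman-type estimate (Section 4);
- a factorization of the slack that gives the local structure of $\mu$ (Section 5).

## 2. Preliminaries

The letters $C,c$ denote positive absolute constants that may change from line to line. Let $\varphi_s$ be the $N(0,s)$ density and $\varphi=\varphi_1$. Put
$$f_s=\varphi_s*\mu,\quad f=f_1,\quad p=f'/f,\quad V=2p'+p^2+\omega^2,\quad G=r-R.$$
Then $\delta(y)=y+p(y)$. Stein's formula $R=1+\varphi*(2p'+p^2)$ turns optimality into
$$G=-\varphi*V,\qquad G\ge0\text{ on }[-m,m],\qquad G=0\text{ on }\operatorname{supp}\mu.\tag{1}$$
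So every interior atom is at least a double zero of $G$.

Let $\psi=\sqrt f$ and $Q(g,h)=2gh''+2g''h-2g'h'+2\omega^2gh$. Direct differentiation gives
$$4\psi''+\omega^2\psi=V\psi,\qquad f'''+\omega^2f'=Vf'+\tfrac12V'f,\qquad f^2V=\tfrac12Q(f,f).\tag{2}$$

Let $\mathcal T=\operatorname{span}\{1,\cos\omega x,\sin\omega x\}$. It contains the square of every solution of $4\psi_0''+\omega^2\psi_0=0$. For $q\in\mathcal T$, the function
$$q_s=q+\omega^{-2}\big(1-e^{\omega^2(1-s)/2}\big)q''\tag{3}$$
satisfies $q_s=\varphi_s*q_0$ and $q_1=q$. Also $\Delta=\frac12Q(q,q)$ is a constant, which vanishes when $q=\psi_0^2$.

**Lemma 3.** *The following hold uniformly in $m$.*

*(a) We have $|p|\le\sqrt2$ on $[-m,m]$, and $f$ decreases in $|y|$ outside this interval. Everywhere, $V(y)\ge(|y|-m)_+^2-2$.*

*(b) For some $c_0\in(0,1)$, $p$ and $V$ are holomorphic on $|\operatorname{Im}z|\le c_0$, with $|p|^2+|V|\le C+C(|\operatorname{Re}z|-m)_+^2$. The function $G$ is entire, and $|G(x+iy)|\le e^{y^2/2}(\varphi*|V|)(x)$.*

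*(c) We have $\omega\le\pi/m$, and $V(y)\to0$ as $d(y)\to\infty$. For $y,y'\in[-m,m]$,*
$$\Big|\log\frac{f(y)}{f(y')}\Big|\le C+C\Big|\log\frac{1+d(y)}{1+d(y')}\Big|.$$

*Proof.* (a) The posterior mean $\delta$ is nondecreasing, so $p'\ge-1$ and $p(y)^2/2\le R(y)$. On $[-m,m]$ we have $R\le1$. The other claims follow from $|\delta|\le m$.

(b) For $|y|\le m$, part (a) gives
$$\mathbb E[e^{v(\theta-y)}\mid Y=y]=e^{v^2/2}f(y+v)/f(y)\le e^{v^2/2+\sqrt2|v|}.$$
Let $\bar y$ be the point of $[-m,m]$ nearest to $y$. By stochastic monotonicity of the posterior, each posterior moment of $\theta-\bar y$ is bounded uniformly in $y\in\mathbb R$. Now use
$$f(y+iv)=f(y)\,e^{v^2/2}\,\mathbb E[e^{iv(\theta-y)}\mid Y=y].$$
For small $|v|$ it shows that $f(y+iv)\ne0$ and $p(y+iv)=\bar y-y+O(1)$. Cauchy's estimate bounds $p'$. The claims about $G$ follow from (1).

(c) Let $d=d(y)>0$. Let $\rho$ be the density $d^{-1}\cos^2(\pi(\theta-y)/2d)$ on $[y-d,y+d]$, and put $g=\varphi*\rho$. Write $I$ for Fisher information. Integrating by parts in (1) gives
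$$\int G\rho+\int g\,(p-g'/g)^2=I(g)-\omega^2.\tag{4}$$
Both terms on the left are nonnegative, and $I(g)\le I(\rho)=\pi^2/d^2$. Taking $y=0$ gives $\omega\le\pi/m$. In general $\int gp^2\le4\pi^2/d^2$, so
$$\int_{|x-y|\le d/2}p^2\le C/d\qquad(d\ge1).$$
With (b) and normal families, this gives $V(y)\to0$. Cauchy–Schwarz on dyadic ranges of $d$ gives the last claim. ∎

We use two standard facts of function theory.

**(A)** Let $J\subset J'$ be real intervals with $|J|=1$ and $|J'|\le20$. Let $F$ be holomorphic and bounded by $C$ in the $c_0$-neighborhood of $J'$, with $\int_J|F|\le\varepsilon\le\frac12$. Then
$$\max_J|F^{(n)}|\le C\varepsilon\log^C(1/\varepsilon)\quad(n\le4),\qquad\max_{J'}|F|\le C\varepsilon^c.$$
For the first bound, apply the Nikolskii and Markov inequalities to Taylor polynomials of degree $\lceil\log(1/\varepsilon)\rceil$ on short subintervals. The second then follows from the two-constants theorem.

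**(B)** Fix rectangles $\Omega'\Subset\Omega$ and let $M\ge1$. Suppose $F$ is holomorphic on $\xi\Omega$, with $|F|\le e^M$ there and $\max_{\xi\Omega'}|F|\ge e^{-M}$. Then on $\xi\Omega'$,
$$F(z)=e^{g(z)}\prod_{j\le n}\frac{z-z_j}\xi,\qquad z_j\in\xi\Omega,\qquad n+|\operatorname{Re}g|+\xi|g'|\le CM.$$
This follows from the Jensen and Harnack inequalities.

## 3. A sign-invariant

For $0<s\le1$, put $\chi(s)=(e^{\omega^2(1-s)}-1)/\omega^2$. Let $\Gamma(p,s)$ be the positive root of
$$\chi\Gamma^2+2\Gamma=p^2+\omega^2.$$
Define
$$W(\cdot,s)=\begin{cases}f_s''/f_s+\omega^2-\Gamma(f_s'/f_s,s),&0<s\le1,\\[2pt] \frac12\varphi_{s-1}*V,&1\le s\le2.\end{cases}$$
Both formulas give $V/2$ at $s=1$. At $s=2$ we have $W=-G/2$.

The point of this definition is that $W$ solves a *linear homogeneous* parabolic equation. For $s>1$ it solves the heat equation. For $s<1$, temporarily write $p=f_s'/f_s$, so that $\partial_sp=\frac12p''+pp'$. Put $\varrho=1+\chi\Gamma$ and $F=p^2+\omega^2-\Gamma=\varrho\Gamma$. Then $W=p'+F$.

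Since $\chi'=-(1+\omega^2\chi)$, implicit differentiation gives
$$\Gamma_p=\frac p\varrho,\qquad\Gamma_{pp}=\frac{1+\omega^2\chi}{\varrho^3},\qquad\Gamma_s=\tfrac12F^2\Gamma_{pp}.$$
Therefore
$$\partial_sW-\tfrac12W''-pW'=\tfrac12\Gamma_{pp}\,p'^2-\Gamma_s=\tfrac12\Gamma_{pp}(p'-F)\,W.$$

We can thus use Sturm's theorem [2]: for a solution of a linear homogeneous parabolic equation with smooth coefficients, the number of sign changes between two curves on which it does not vanish is nonincreasing in time.

We record one identity for later use. If $q\in\mathcal T$ and $X=q_s''/q_s+\omega^2$, then (3) gives
$$q_s^2\big(\chi X^2+2X-(q_s'/q_s)^2-\omega^2\big)=e^{\omega^2(1-s)}\Delta.\tag{5}$$

**Lemma 4.** *Let $\gamma:(0,2]\to(-m,0)$ be continuous. Suppose $\gamma(s)=\theta_j$ for small $s$, and $W(\gamma(s),s)<0$ for all $s$. Then $\theta_j<\gamma(2)<\theta_{j+1}$.*

*Proof.* For $s\le1$, the bound $\Gamma\le(p^2+\omega^2)/2$ gives
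$$W(x,s)\ge\frac{\operatorname{dist}(x,\operatorname{supp}\mu)^2}{2s^2}-\frac1s.$$
With Lemma 3(a), this shows that $W(-m-2,s)>0$ for all $s\in(0,2]$.

As $s\to0$, we have $sW(\theta_l+v\sqrt s,s)\to v^2-1$ in $C^1[-2,2]$ for every $l$. So for small $s$, $W$ has exactly one sign change on each side of each atom, and no others. It then has $2j-1$ sign changes to the left of $\gamma$, and $2(K-2j+1)$ between $\gamma$ and $-\gamma$.

Let $i$ be the number of atoms less than $\gamma(2)$. By analyticity, $G$ is positive somewhere in each gap between atoms. For $s<2$ close to $2$, $W(\cdot,s)$ takes a positive value near each interior atom. Otherwise the strong maximum principle would make $G$ positive at that atom.

At such a time, the two regions therefore contain at least $2i-1$ and $2(K-2i)$ sign changes respectively. Since $W$ is even, Sturm's theorem applies to both. It gives $i\le j$ and $i\ge j-\frac12$, so $i=j$. ∎

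## 4. The deviation cannot decay too fast

**Lemma 5.** *If $D$ is sufficiently large and $m\ge10D$, then $|V(y)|\ge e^{-D\log^2D}$ for some $y$ with $D\le d(y)\le3D$.*

*Proof.* Suppose this fails along a sequence $D\to\infty$. Translate the parameter interval to $[0,2m]$, and scale $\mu$ so that $f(0)=1$. By Lemma 3,
$$D^{-C}\le f\le D^C\text{ on }[0,3D],\qquad \mu([x,x+1])\le Cf(x)\le Ce^{\sqrt2|x|}.$$
Put $b=\log^{3/2}D$ and define $y_0$ by
$$\sup_{y\le3D}e^{by/2}|V(y)|=e^{by_0/2}.\tag{6}$$
Since $V(-2)\ge2$ and $V$ is bounded on $[0,D]$, we have $-2\le y_0\le D+1$. By (6) and (A), $|V|\le e^{-cb}$ on $[y_0-10,3D]$. In particular $y_0>8$.

Let $\psi_0$ solve $4\psi_0''+\omega^2\psi_0=0$ with the Cauchy data of $\psi$ at $2D$. Put $q=\psi_0^2$ and $h=f-q$. Variation of constants in (2) gives $\psi_0\ge D^{-C}$ on $[y_0-8,3D]$, and
$$|h(y)|\le D^Ce^{-b(y-y_0)/2}\qquad(y\le3D).$$
For $y<0$ the last bound is trivial. Concavity gives $|\psi_0'|\le\psi_0/4$ on $[y_0-4,2D]$. Hence $q_0\ge q/2\ge D^{-C}$ there, by (3).

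Let $\zeta$ be a smooth cutoff equal to $1$ on $(-\infty,2D]$ and to $0$ on $[2D+1,\infty)$. Put $G_1=-\varphi*(\zeta V)$. Our supposition has two consequences:

- On $(-\infty,2D]$, we have $G_1-G=O(e^{-10bD})$.
- For $x\ge2D$, $G_1$ and its first four derivatives are $O(e^{-10bD-(x-3D)_+^2/4})$.

Complementary slackness therefore gives $\int e^{bx}G_1\,d\mu=o(1)$. On the other hand,
$$\Big|\int e^{bx}G_1\,(d\mu-q_0\,dx)\Big|=e^{b^2/2}\Big|\int e^{by}(\zeta V)(y)\,h(y+b)\,dy\Big|\le D^Ce^{by_0}.$$
The part of $\int e^{bx}G_1q_0$ over $x\le y_0-4$ obeys the same bound. Since $G\ge0$ on $[y_0-4,2D]$, we obtain
$$\int_{y_0-4}^{2D}e^{bx}|G_1|\le D^Ce^{by_0}.$$
By (A), $|G_1^{(n)}(x)|\le D^Ce^{b-b(x-y_0)}$ for $n\le4$ and $0\le x\le2D$. For $x\le y_0$ this bound is trivial.

Now put $\mathcal J=\int e^{by}(\zeta V)'(f'''+\omega^2f')\,dy$. Moving the convolution to the other factor gives
$$\mathcal J=\int(\partial^3+\omega^2\partial)\big[e^{b\theta+b^2/2}G_1'(\theta+b)\big]\,d\mu(\theta).$$
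Hence $|\mathcal J|\le D^Ce^{by_0+b-b^2/2}+o(1)$.

Let $\|\cdot\|$ be the norm of $L^2([0,2D],e^{by}f\,dy)$. By (2) and $|p|\le\sqrt2$,
$$\mathcal J\ge\tfrac12\|V'\|^2-\sqrt2\,\|V\|\|V'\|-C.$$
Here (A) controls the contribution of $[2D,2D+1]$. Integration by parts gives
$$(b-\sqrt2)\|V\|^2\le2\|V\|\|V'\|+o(1).$$
Together these imply $\|V\|^2+\|V'\|^2\le D^Ce^{b(y_0-1)}$.

Integrating $(e^{by}V^2)'$ now gives $e^{by}V^2\le D^Ce^{b(y_0-1)}=o(e^{by_0})$ on $[0,2D]$. On the rest of $(-\infty,3D]$ we have $e^{by}V^2=O(1)$. This contradicts (6). ∎

## 5. The local law

The next proposition says that where $V^2$ has size $e^{-\xi^2}$, it decays toward the center at rate $\pi/\xi$, and the atoms have density $\xi/2\pi$.

**Proposition 6.** *Consider a sequence of parameters $(m,x_0,\xi,b,L,N)$ with $x_0\le0$, $\xi\to\infty$, $L$ an integer, and*
$$\log^2\xi\le L\le\xi^{o(1)},\qquad\log\xi+|b|L\le N\le\xi^{o(1)},\qquad d(x_0)/(L\xi)\to\infty.$$
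*Suppose that*
$$V(x_0)^2=e^{-\xi^2},\qquad V(x_0+x)^2\le e^{-\xi^2-bx+N}\quad(|x|\le100L\xi).$$
*Put $a=b\xi$. Then:*

*(i) $a\ge\pi-N^C/L-o(1)$.*

*(ii) If $x_0+L\xi\le0$, then $a\le\pi+N^C/L+o(1)$.*

*(iii) If $b=0$, every interval $J\subset[x_0-L\xi,x_0]$ contains $\xi|J|/2\pi+O(\xi^{o(1)})$ atoms. Moreover, $|G(z)|\ge e^{-\xi^2}$ for some $z$ with $|z-x_0|\le2\xi$.*

### Conventions for the proof

Translate $x_0$ to $0$ and scale $\mu$ so that $f(0)=1$. Scaling does not change $V$, $G$ or $W$. The *center* is the midpoint of the parameter interval. Write $z=x+iy$, and put
$$t(z)=\xi^2+bz,\qquad\beta=\frac b{2\xi},\qquad\Phi_0(z)=\xi z+\tfrac12\beta z^2,\qquad k=\xi+\beta x.$$
Then $|e^{i\Phi_0(z)}|=e^{-ky}$. In the *window* $|x|\le100L\xi$, we have $k=\xi+O(N)$ and $t(x)=k^2+O(N^2)$.

We write $X\lesssim X'$ for $|X|\le e^{N^C}X'$. This notation absorbs powers of $\xi$. Thus the bounds below pass to derivatives, by Cauchy's estimate on discs of radius $1/\xi$.

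Estimates are asserted for $x$ in the window. We shrink it by $L\xi$ at each end when needed, fewer than fifty times in all. This has two uses.

- **Tails.** Both $f(x)$ and $\mu([x,x+1])$ are $O(e^{\sqrt2|x|})$, and $V(x)=O(1+x^2)$. So the exterior of the old window contributes $O(e^{-L^2\xi^2/5})$ to our real Gaussian convolutions on the new window.
- **Three lines.** Suppose a holomorphic function is bounded by $e^{C\xi^2}$ on a rectangle of height at most $2\xi$ over the window, and is $\lesssim1$ on the horizontal sides. Then it is $\lesssim1$ over the new window, because the vertical sides have harmonic measure $O(e^{-L})$.

### Step 1. A reference solution

Let $\psi_0$ solve $4\psi_0''+\omega^2\psi_0=0$, with the Cauchy data of $\psi$ at the end of the window where $t$ is largest. Let $M_0$ be the maximum of $\psi$ on the window. By (2), $\psi-\psi_0\lesssim M_0e^{-t/2}$.

Since $\omega L\xi\to0$, the function $\psi_0/M_0$ is within $o(1)$ of an affine function on $|z|\le200L\xi$. On the window, that affine function is at least $-o(1)$ and has maximum $1+o(1)$. As $\psi(0)=1$, it follows that $M_0\le3$.

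Put $q=\psi_0^2$ and $h_s=f_s-q_s$. After shrinking the window, we have for $0\le s\le3$, $|y|\le10\xi$ and all $n\ge0$,
$$\operatorname{Re}q_s\ge c,\qquad|q_s^{(n)}|\le C(L\xi)^{-n},\qquad h_1(x)\lesssim e^{-t(x)/2}.\tag{7}$$
Globally, $|q_s(z)|\le C(1+|z|)^2e^{\omega|y|}$.

### Step 2. Splitting off the high frequencies

Let $\tau\in\{1,2\}$ and suppose that $h_\tau(x)\lesssim e^{-\tau t(x)/2}$. Positivity of $\mu$ gives $h_\tau(z)\lesssim e^{y^2/2\tau}$. Apply three lines to $h_\tau e^{\tau t/2+i\Phi_0}$ on $0\le y\le\tau\xi$. Combining the two bounds gives, for all $y$,
$$h_\tau(z)\lesssim\exp\Big(-\frac{\tau k^2}2+k|y|+\frac{(|y|-\tau k)_+^2}{2\tau}\Big).\tag{8}$$

For $0<\eta_0<\xi$, define
$$H(z)=2\int_{\eta_0}^\infty\varphi_{1/\tau}(\eta)\,h_\tau(z-i\tau\eta)\,d\eta\qquad(y>0),$$
$$P(z)=q_0(z)+\int_{-\eta_0}^{\eta_0}\varphi_{1/\tau}(\eta)\,h_\tau(z-i\tau\eta)\,d\eta.$$
The contribution of $q$ to $H$ is entire. The contribution of $\mu$ equals
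$$\frac i\pi\int\frac{e^{-(z-\theta)^2/2\tau+i\eta_0(z-\theta)}}{z-\theta}\,d\mu(\theta).\tag{9}$$
So $H$ is meromorphic on $\mathbb C$. Its poles are exactly the atoms, with residues $i\mu(\{\theta\})/\pi$.

Put $H^*(z)=\overline{H(\bar z)}$. Formula (9) and the identity $\int\varphi_{1/\tau}(\eta)q_\tau(z-i\tau\eta)\,d\eta=q_0(z)$ give
$$H+H^*=-2P,\qquad\operatorname{Re}H(\cdot+i0)=\mu-P.\tag{10}$$
The second equality holds in the sense of distributions.

Because $G$ vanishes doubly at interior atoms, $GH$, $GH^2$ and $GHH^*$ are holomorphic over the window. By (9) and Lemma 3(b), they are bounded by $e^{C\xi^2}$ for $|y|\le2\xi$.

### Step 3. The slack is quadratically small

Take $\tau=1$ and $\eta_0=\xi-N^{C_0}$, with $C_0$ a large constant. By (8),
$$P(x)-q_0(x)\lesssim e^{-(k-\eta_0)^2/2},\qquad H(x+i\eta_0)\lesssim e^{-k\eta_0}.$$
In particular $P\ge c$ on the real axis. Lemma 3(b) gives $G(z)\lesssim e^{(y^2-k^2)/2}$. Hence $GHe^t\lesssim1$ on the line $y=\eta_0$.

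Integrate $GHe^t\exp(-\cosh((z-x_1)/\xi))$ around the rectangle $|x-x_1|\le L\xi$, $0\le y\le\eta_0$. The vertical sides are negligible. On the bottom side, $\operatorname{Re}(GH)=-GP$ has constant sign by (1). Thus $\int_{|x-x_1|\le\xi}Ge^t\lesssim1$, and (A) gives
$$G(x)\lesssim e^{-t(x)}.$$

We extend this bound to complex $z$. For $0\le y\le\xi$, apply three lines to $Ge^{t+i\Phi_0}$. For $\xi\le y\le\xi+1$, use $G\lesssim e^{(y^2-k^2)/2}$.

For larger $y$, note that by (2), (7) and (8), $V$ is holomorphic over the window for $|y|\le\xi/4$, with $V\lesssim e^{-k^2/2+k|y|}$. In the integral $G=-\varphi*V$, move the contour to height $\min(y-\xi,\xi/4)$ over the window, and to height $c_0$ outside it. Altogether, for all $y$,
$$G(z)\lesssim e^{-k^2+k|y|+(|y|-k-\xi/4)_+^2/2}+e^{-L^2\xi^2/5+(|y|-c_0)^2/2}.\tag{11}$$

It follows that
$$-2W(x,2-\sigma)=\int\varphi_\sigma(y)\,G(x+iy)\,dy\qquad(0<\sigma\le1).\tag{12}$$
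For $\sigma<1$ this is Fubini's theorem. The bound (11) justifies the limit $\sigma\to1$.

### Step 4. Improving the reference solution

For $w\in\{q,q',q'',q^2\}$ and $g$ of at most exponential growth,
$$\varphi*(wg)=\sum_{n\ge0}\frac{(\varphi*w)^{(n)}(\varphi*g)^{(n)}}{n!}.$$
Indeed, for an exponential $w$ this is Taylor's formula. By (7), $(\varphi*w)^{(n)}=O((2/L\xi)^n)$. So Cauchy's estimate gives the implication
$$\varphi*g\lesssim e^{-t(x)}\text{ for }|y|\le1/\xi\quad\Longrightarrow\quad\varphi*(wg)(x)\lesssim e^{-t(x)}.\tag{13}$$

By (2), $h_2'''+\omega^2h_2'=\varphi*(Vf'+\frac12V'f)$. Substitute $f=q+h_1$. The terms containing $h_1$ are products of two factors $\lesssim e^{-t/2}$. The terms containing $q$ are covered by (11) and (13). Hence
$$h_2'''+\omega^2h_2'\lesssim e^{-t}.$$

Add an element of $\mathcal T$ to $q$ so that $h_2,h_2',h_2''$ vanish at the end of the window where $t$ is largest. The added element is $\lesssim e^{-t/2}$, so (7) still holds. Variation of constants now gives $h_2(x)\lesssim e^{-t(x)}$. Thus (8) also holds for $\tau=2$.

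The constant $\Delta$ may no longer vanish. However,
$$\Delta=f^2V-Q(q,h_1)-\tfrac12Q(h_1,h_1).$$
Convolving with $\varphi$ and using (13) shows that $\Delta\lesssim e^{-t}$.

### Step 5. Four bounded functions

From now on, $H$ and $P$ are defined with $\tau=2$ and $\eta_0=\xi/2$. We claim that
$$H\lesssim e^{-ky}\quad(1/\xi\le y\le1.1\xi),\qquad P-q_0\lesssim e^{-\xi^2/13}\quad(|y|\le\xi/6).\tag{14}$$
Indeed, (8) bounds the integrand of $H$ by the exponential of
$$\begin{cases}-ky-(\eta-k)^2+(\eta-k-y/2)_+^2,&2\eta\ge y,\\ ky-(k+\eta)^2\le-ky,&2\eta<y.\end{cases}$$
The exponent for $P$ is at most $k|y|-(k-|\eta|)^2$. This proves (14).

By (10) and Cauchy's theorem, for $0<s\le1$ and $v>0$,
$$h_s(x)=\operatorname{Re}\int_{\operatorname{Im}z=v}\varphi_s(x-z)H(z)\,dz+\mathcal E_s(x),\tag{15}$$
where
$$\mathcal E_s(x)=\int_{|\eta|<\xi/2}\varphi_{1/2}(\eta)\,h_{2+s}(x-2i\eta)\,d\eta.$$
To bound $\mathcal E_s$, compute $h_{2+s}=\varphi_s*h_2$ along the line of height $-2(1-s)\eta$. By (8), the resulting exponent is
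$$-\tfrac s2k^2-(k-|\eta|)^2+\tfrac s2(k-2|\eta|)^2.$$
So $\mathcal E_s$ and its first two derivatives are $\lesssim e^{-sk^2/2-\xi^2/9}$.

Define
$$\tilde H=He^{-i\Phi_0},\qquad\tilde G=Ge^{t+i\Phi_0},\qquad\lambda=GHH^*e^t,\qquad T=GH^2e^{t-i\Phi_0}.$$
By (11) and (14), $\tilde H,\tilde G\lesssim1$ for $1/\xi\le y\le1.1\xi$. The same bounds and (10) give $\lambda,T\lesssim1$ on the lines $y=\pm\xi/6$. By three lines, $\lambda,T\lesssim1$ for $|y|\le\xi/6$.

The hypothesis $|V(0)|=e^{-\xi^2/2}$ gives two lower bounds.

- By (12) with $\sigma=1$, we have $1\le2\int_0^\infty\varphi(y-\xi)|\tilde G(iy)|\,dy$. With (11), this gives $|\tilde G(iy)|\ge\frac13$ for some $|y-\xi|\le\xi/100$. This proves the last assertion of (iii).
- By (2), $V(0)\lesssim|\Delta|+\max_{n\le2}|h_1^{(n)}(0)|$. With (15) for $s=1$ and $v=\xi$, this gives $|\tilde H(x+i\xi)|\ge e^{-N^C}$ for some $|x|\le\xi/100$.

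### Step 6. The local structure of the prior

Put
$$\Lambda=\tilde G\tilde H,\qquad\mathcal M(x)=\frac1\xi\int_1^\xi\log|\Lambda(x+iy)|\,dy.$$
Then $\mathcal M\le N^C$.

Let $|x_1|\le L\xi$. Suppose that each of $|\tilde G|$ and $|\tilde H|$ is at least $e^{-N^C}$ somewhere in the box $|x-x_1|\le\xi$, $\xi/2\le y\le1.01\xi$. Over $|x-x_1|\le2\xi$, apply (B) to $\tilde G$ and $\tilde H$ at heights $\xi/8\le y\le1.05\xi$.

We have $T=\tilde G\tilde H^2$ and $\lambda=\Lambda H^*$. Also $H^*=-2q_0+O(e^{-\xi/2})$ for $1\le y\le\xi/6$. So $|\lambda|$ and $|T|$ are at least $e^{-N^C}$ somewhere with $\xi/8\le y\le\xi/7$. We may therefore apply (B) to $\lambda$ and $T$ on $|y|\le\xi/7$. These four factorizations show that $\mathcal M(x_1)\ge-N^C$.

By Step 5, all this applies to $x_1=0$. Fix $C_1$ with $\mathcal M(0)\ge-N^{C_1}$, and call $x_1$ *regular* if $\mathcal M(x_1)\ge-N^{C_1}$. Because $\tilde G,\tilde H\lesssim1$, every regular point satisfies the supposition above, with uniform constants. So the four factorizations hold near every regular point.

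Fix a regular $x_1$, and put
$$B=-T/\lambda,\qquad S=-H/H^*=Be^{i\Phi_0}.$$
On the real axis $|S|=1$, so $S=e^{i\Phi}$ with $\Phi$ real analytic. By (10),
$$H=\frac{2PS}{1-S},\qquad G=-\frac{\lambda e^{-t}(1-S)^2}{4P^2S}=\frac{\lambda e^{-t}}{2P^2}(1-\cos\Phi).\tag{16}$$
Comparing poles and residues gives
$$\theta\text{ is an atom}\iff\Phi(\theta)\in2\pi\mathbb Z,\qquad\mu(\{\theta\})=\frac{2\pi P(\theta)}{\Phi'(\theta)}.\tag{17}$$

Call $x\in[x_1-\xi,x_1+\xi]$ *good* if it lies at distance at least $\xi^{0.9}$ from the center and from the real part of every zero in the four factorizations. The other points have total length at most $\xi^{0.9+o(1)}$.

Within horizontal distance $\xi^{0.2}$ of a good point, each of the four functions has, in its rectangle, modulus at least $\exp(-\xi^{o(1)})$ and logarithmic derivative $O(\xi^{-0.8})$. In particular $\Phi'=(1+o(1))\xi$ there, and $|S|\le e^{-\xi y/2}$ for $0\le y\le\xi/7$. At those heights,
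$$\tilde H=\frac{2PB}{1-S},\qquad\tilde G=-\frac{\lambda(1-S)^2}{4P^2B}.\tag{18}$$

Let $A\to\infty$ sufficiently slowly, and put $s_0=A/\xi^2$. We have proved the following.

**Slow variation.** Within horizontal distance $\xi^{0.2}$ of a good point, at heights between $A/(3\xi)$ and $1.05\xi$, both $\tilde H$ and $\tilde G$ have modulus at least $\exp(-\xi^{o(1)})$. Over distances up to $\xi^{0.2}$, they change by a factor $1+o(1)$.

### Step 7. The sign of $W$

Fix a good point $x$ to the left of the center. Let $\theta_j$ be a nearest atom, and normalize $\Phi(\theta_j)=0$. Below, $|x'-x|\le\xi^{0.1}$ and $k=\xi+\beta x'$. All errors are uniform. We consider four ranges of time.

**Range I: $0<s\le s_0$.** By (17), the atoms within distance $1$ of $\theta_j$ lie at $\theta_j+(1+o(1))2\pi n/\xi$, and their masses are asymptotically equal. The other atoms contribute negligibly. Put $v=s\xi^2$. For fixed $A$, Poisson summation gives, uniformly in $0<v\le A$,
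$$\frac{s f_s''(\theta_j)}{f_s(\theta_j)}=-\frac{v\sum_n n^2e^{-vn^2/2}}{\sum_n e^{-vn^2/2}}+o(1).$$
The main term is negative and bounded away from zero. Since $W\le f_s''/f_s+\omega^2$, we get $W(\theta_j,s)<0$. This persists if $A\to\infty$ slowly enough.

**Range II: $s_0\le s\le1$.** Put
$$E_s=(\varphi_s*e^{i\Phi_0})(x')=(1-i\beta s)^{-1/2}\exp\Big(i\Phi_0(x')-\frac{sk^2}{2(1-i\beta s)}\Big),$$
and let $Z_s=E_s\tilde H(x+is\xi)$. In (15), integrate along the horizontal line through the saddle point
$$z_s=x'+\frac{isk}{1-i\beta s}=x'+is\xi+O(sN).$$
At $z=z_s+v$, the integrand is $(1+o(1))E_s\varphi_s(v)e^{i\beta v^2/2}\tilde H(z)$.

Slow variation applies for $|v|\le\xi^{0.1}$. The rest of the line is negligible, by (14) inside the window and by (9) outside it. Differentiating $n\le2$ times in $x'$ inserts a factor $(i\xi)^n$, with a relative error whose Gaussian mean is $O(A^{-1/2})+o(1)$. The term $\mathcal E_s$ is also negligible. Thus
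$$h_s^{(n)}(x')=\operatorname{Re}\big[(i\xi)^nZ_s(1+o(1))\big]\qquad(n=0,1,2).$$

Here $Z_s=o(1)$. This follows from (18) if $s\xi\le1$, and from $\tilde H\lesssim1$ otherwise.

By (5), the expression defining $W$ is $O(|\Delta|)=o(|Z_s|)$ when $f_s$ is replaced by $q_s$. Since $|\Gamma_p|\le|p|$, it follows that
$$W=h_s''/f_s+O(\xi|Z_s|+\xi^2|Z_s|^2).$$
So $-W(x',s)$ is a positive multiple of $\cos(\arg Z_s)+o(1)$.

**Range III: $s=2-\sigma$ with $s_0\le\sigma\le1$.** Replacing $G$ by $e^{-t-i\Phi_0}$ in the integral (12) gives
$$E'_\sigma=(1-i\beta\sigma)^{-1/2}\exp\Big(-t(x')-i\Phi_0(x')-\frac{\sigma(b+ik)^2}{2(1-i\beta\sigma)}\Big).$$
Put $Z'_\sigma=E'_\sigma\tilde G(x+i\sigma\xi)$. Using (11), move the vertical line in (12) so that it passes through the saddle point
$$x'+\frac{\sigma(b+ik)}{1-i\beta\sigma}=x'+i\sigma\xi+O(\sigma N).$$
The two halves of this line give conjugate contributions. On the upper half, at vertical displacement $v$ from the saddle, the integrand is $(1+o(1))E'_\sigma\varphi_\sigma(v)e^{i\beta v^2/2}\tilde G$.

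By (11), the part with $|v|>\xi^{0.1}$ is negligible. In the remaining part, heights below $A/(3\xi)$ have Gaussian mass $o(1)$, and there $\tilde G=O(|\tilde G(x+i\sigma\xi)|)$ by (18). Slow variation applies at the other heights. Hence
$$-W(x',2-\sigma)=\operatorname{Re}[Z'_\sigma(1+o(1))].$$

**Range IV: $s=2-\sigma$ with $0\le\sigma\le s_0$.** For fixed $A$, the integral (12) is concentrated on $|y|=O(1/\xi)$. By (16), $-W(x',2-\sigma)$ is a positive multiple of
$$1-e^{\sigma\xi^2/2}\cos\Phi(x')+o(1).$$
So $W<0$ wherever $\cos\Phi(x')\le0$. Again this persists for slowly growing $A$.

### Step 8. The phase turns by half a period

Define $\vartheta(x',s)=\arg Z_s$ in Range II, and $\vartheta(x',s)=-\arg Z'_{2-s}$ in Range III, using continuous branches. In both ranges, $\partial_{x'}\vartheta=(1+o(1))\xi$.

By (18), we can choose the first branch so that $\vartheta(x',s_0)=\Phi(x')+o(1)$. At $s=1$, both phases describe the sign of the same function over a full period. So we can choose the second branch to agree with the first up to $o(1)$ there. At the other end, (18) gives
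$$\vartheta(x',2-s_0)\equiv\Phi(x')+\pi+o(1)\pmod{2\pi}.\tag{19}$$

Let $\alpha(x)$ be the increment of $\arg\Lambda$ along the segment from $x+i$ to $x+i\xi$. Up to an error $o(1+|a|)$, the total change of $\vartheta$ has three parts:

- $E_s$ contributes $-\beta k^2/2$, which is asymptotic to $-a/4$.
- $E'_\sigma$ contributes $-bk+\beta k^2/2$, which is asymptotic to $-3a/4$.
- $\tilde H$ and $\tilde G$ together contribute $\alpha(x)$.

Thus
$$\vartheta(x',2-s_0)=\Phi(x')+\alpha(x)-a+o(1+|a|).\tag{20}$$

Throughout Ranges II and III, $|\vartheta-\Phi|\le\xi^{1+o(1)}$. So $\vartheta(\cdot,s)$ has a unique zero $\gamma(s)$, within $\xi^{o(1)}$ of $x$. Extend $\gamma$ by $\theta_j$ in Range I, and by the constant $\gamma(2-s_0)$ in Range IV.

By Step 7 and (19), $W<0$ along $\gamma$. Its jumps at $s_0$ and $1$ have size $o(1/\xi)$, and can be smoothed out inside the open set $\{W<0\}$.

Lemma 4 and (17) now give $0<\Phi(\gamma(2))<2\pi$. By (19), $\Phi(\gamma(2))=\pi+o(1)$. Then (20) gives
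$$\alpha(x)=a-\pi+o(1+|a|).$$

By the factorizations, $\mathcal M$ is absolutely continuous, and $|\alpha|\le N^C$ almost everywhere. The Cauchy–Riemann equations give $\mathcal M'=\alpha/\xi$. Points that are not good therefore contribute only $o(1)$ to increments of $\mathcal M$. We conclude that
$$\mathcal M(x+\xi)-\mathcal M(x)=a-\pi+o(1+|a|)\tag{21}$$
whenever $[x,x+\xi]$ lies to the left of the center and has a regular endpoint.

Suppose $a\le\pi-\varepsilon$ along a subsequence, for a fixed $\varepsilon>0$. Start at $0$ and move left in steps of length $\xi$. By (21), each step increases $\mathcal M$ by at least $(\pi-a)/2$, so each new point is regular. After $L$ steps, the bound $\mathcal M\le N^C$ gives $L(\pi-a)\le N^C$. This proves (i). If $a\ge\pi+\varepsilon$, move right instead. This proves (ii).

If $b=0$, the same argument shows that $0,-\xi,\dots,-L\xi$ are all regular. By (17), $\Phi$ crosses $2\pi\mathbb Z$ only upward. So the number of atoms in $J$ is the increment of $\Phi/2\pi$, up to $O(1)$. Finally, $\Phi=\xi x+\arg B$, and by (B) the function $\arg B$ varies by at most $N^C$ on each interval of length $\xi$. This proves (iii). ∎

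## 6. Proofs of the theorems

Put
$$u(y)=\big(\log_+V(y)^{-2}\big)^{3/2}\in[0,\infty].$$
In this variable, the decay rate in Proposition 6 becomes the constant slope $\kappa_*$.

**Lemma 7.** *Along a sequence, suppose that $x_0\le0$ and $\xi=u(x_0)^{1/3}\to\infty$. Put $L=\lceil e^{\sqrt{\log\xi}}\rceil$ and $I=[x_0-100L\xi,x_0+100L\xi]$, and assume $d(x_0)/(L\xi)\to\infty$. Let $\Psi\in C^{1,1}(I)$ satisfy $\Psi\le u$, with equality at $x_0$, and*
$$|\Psi'(x_0)|\le\xi^{1+o(1)},\qquad|\Psi''|\le\xi^{-2}+\Psi'(x_0)^2\xi^{-3}\log^5\xi.$$
*Then $\liminf\Psi'(x_0)\ge\kappa_*$. If also $I\subset(-\infty,0]$, then $\Psi'(x_0)\to\kappa_*$.*

*Proof.* Taylor expansion of $\Psi^{2/3}$ verifies the hypotheses of Proposition 6, with
$$a=b\xi=\tfrac23\Psi'(x_0),\qquad N=C(\log\xi+|b|L+b^2L^2\log^5\xi).$$
If $|b|L\le1$, then $N^C/L\to0$, and (i) and (ii) give the claims. If $|b|L>1$, then $|a|>\xi/L$, while $N^C=\xi^{o(1)}$. In that case (i) excludes negative $a$, and (ii), when it applies, excludes positive $a$. ∎

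### A lower bound on $u$

We claim that, uniformly in $m$,
$$u(y)\ge(\kappa_*-o(1))\,d(y)\qquad\text{as }d(y)\to\infty.\tag{22}$$
Otherwise there are $\kappa<\kappa_*$ and $\varepsilon>0$ with $u(y)<(\kappa-\varepsilon)d_1$ along a sequence $d_1=d(y)\to\infty$.

Let $\langle x\rangle=|x|$ for $|x|\ge m^{0.9}$, and $\langle x\rangle=(x^2+m^{1.8})/(2m^{0.9})$ otherwise. Put
$$\Psi(x)=\kappa\big(m-\langle x\rangle-2\sqrt{d_1}\big).$$
The minimum of $u-\Psi$ on $\{d(x)\ge\sqrt{d_1}\}$ is negative. By symmetry it is attained at some $x_0\le0$.

There $d(x_0)>2\sqrt{d_1}$ and $u(x_0)<\kappa d(x_0)$. Also $u(x_0)\to\infty$, by Lemma 3(c). So Lemma 7 applies to $\Psi$ plus a constant. It contradicts $\Psi'\le\kappa$, which proves (22).

### An upper bound on $u$

Regard $u$ as a function of $d$ on the left half of the interval, and put $\bar u(d)=\min_{d\le d'\le m}u(d')$. We claim that
$$\bar u(d)=(\kappa_*+o(1))\,d\qquad\text{as }d\to\infty\text{ with }d+2\sqrt d\le m.\tag{23}$$
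Otherwise, by (22), there are $\kappa>\kappa_*$ and $\varepsilon>0$ with $\bar u(d_1)>(\kappa+\varepsilon)d_1$ along such a sequence.

Put $D=\log d_1$ and $g(d)=\sqrt d\,e^{-D/d}$. Define
$$\Psi_\nu(d)=\kappa(d-2\sqrt D)+\begin{cases}\nu g(d),&\nu\ge0,\\ \nu,&\nu<0.\end{cases}$$
Take the largest $\nu$ for which $\Psi_\nu\le u$ on $[\sqrt D,d_1+\sqrt{d_1}]$. Lemma 5 gives $\nu\le D\log^4D$.

Let $d_0$ be a contact point, and put $\xi^3=u(d_0)$. Since $\Psi_\nu<(\kappa+\varepsilon)d_1$, we have $d_0<d_1$ and $\xi^3=O(d_1)$. Since $\Psi_\nu\le o(1)$ on $[\sqrt D,2\sqrt D]$, we have $d_0>2\sqrt D$. By (22), $\xi^3\ge d_0$, so $\log D=O(\log\xi)$.

We check the hypotheses of Lemma 7. If $\nu\le0$ or $d_0\le D/\log^2D$, then $\xi^3=O(d_0)$. In that case $\Psi_\nu$ is affine on the window up to $O(D^{-10})$ in $C^2$, and the hypotheses hold.

Otherwise $\nu g(d_0)\le\xi^3$ and $\xi^2=O(d_0\log^4D)$. The window then has length at most $d_0^{1/2+o(1)}$, and differentiation gives
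$$\frac{\xi^3}{2d_0}\le\Psi_\nu'(d_0)\le\kappa+\frac{C\xi^3\log^2D}{d_0},\qquad|\Psi_\nu''|\le\frac{C\xi^3\log^4D}{d_0^2}.$$
These bounds again imply the hypotheses.

In both cases the window lies in $[\sqrt D,d_1+\sqrt{d_1}]$, and hence to the left of the center. Lemma 7 contradicts $\Psi'_\nu\ge\kappa$. This proves (23).

### Proof of Theorem 1

Let $d_1\to\infty$ with $d_1\le m$. Consider $d$ in the range $[\frac12d_1^{0.6},\,d_1-\frac12d_1^{0.6}]$, and put $\ell=\ell(d)=d^{1/3}e^{\sqrt{\log d}}$. When $\xi\asymp d^{1/3}$, the window in Lemma 7 has length $o(\ell)$. Call $d$ a *record* if $u(d)=\bar u(d)$.

First, the minimum defining $\bar u(d)$ is attained in $[d,d+\ell]$. Otherwise a constant would touch $u$ from below on a whole window, contrary to Lemma 7. So every such interval contains a record.

Second,
$$\bar u(d+\ell)\le\bar u(d)+20\ell.\tag{24}$$
Suppose not, and minimize $u(d')-10d'$ over $[d/2,d+2\ell]$. By the previous paragraph, the minimum is at most $\bar u(d)-10d$. The failure of (24) excludes a minimizer in $[d+\ell,d+2\ell]$. Estimates (22) and (23) exclude one in $[d/2,0.9d]$. So a line of slope $10$ touches $u$ from below on a whole window, again contrary to Lemma 7.

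At a record $d$, apply Proposition 6 with
$$\xi^3=u(d),\qquad b=0,\qquad L=\lceil3\ell/\xi\rceil,\qquad N=C\ell/\xi.$$
Its hypothesis on $V$ follows from a bounded number of applications of (24). Part (iii) counts the atoms in every subinterval of $[d-3\ell,d]$.

Records occur in every interval of length $\ell$, and $\xi\sim(\kappa_*d)^{1/3}$ by (23). Hence, uniformly for $d_1^{0.6}\le d\le d_1-d_1^{0.6}$, the interval $[d,d+\ell]$ contains
$$(1+o(1))\,\frac{\ell\,(\kappa_*d)^{1/3}}{2\pi}$$
atoms. Summing over consecutive intervals gives
$$(1+o(1))\int_0^{d_1}\frac{(\kappa_*v)^{1/3}}{2\pi}\,dv=(1+o(1))\,\frac3{8\pi}\,\kappa_*^{1/3}d_1^{4/3}.$$

Two end pieces of length $O(d_1^{0.6})$ remain. Within distance $O(d_1^{0.6})$ of each, there is a complex point where $|G|\ge e^{-Cd_1^{2/3}}$. For the outer piece, Lemma 3(a) gives $G(-m-2)\le-2$. For the inner piece, use Proposition 6(iii) at a nearby record.

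By Lemma 3(b) and Jensen's formula, each piece contains $O(d_1^{1.2})$ zeros of $G$. This is $o(d_1^{4/3})$, which proves the first assertion. The formula for $K(m)$ follows by symmetry. ∎

### Proof of Theorem 2

Let $\psi_0(y)=\cos(\omega y/2)$. It is positive and concave on $(-m,m)$, because $\omega\le\pi/m$. Put $p_0=2\psi_0'/\psi_0=-\omega\tan(\omega y/2)$. The quantity to be estimated is $|p-p_0|$.

Both $\psi$ and $\psi_0$ are even, so (2) gives
$$(p-p_0)(y)=\frac12\int_0^yV(v)\,\frac{\psi(v)\psi_0(v)}{\psi(y)\psi_0(y)}\,dv.$$
By Lemma 3(c) and concavity, the ratio in the integrand is at most $C(d(v)/d(y))^C$. The upper bound now follows from (22).

For the lower bound, note that
$$V=2(p-p_0)'+(p+p_0)(p-p_0).$$
If $|p-p_0|\le\varepsilon$ on $\{d(y)\ge d\}$, then (A) gives $|V|\le C\varepsilon\log^C(1/\varepsilon)$ there. By (23), the maximum of $|V|$ on this set is $\exp(-(\frac12+o(1))(\kappa_*d)^{2/3})$. The lower bound follows. ∎
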